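\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tn}{\textnormal}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wT}{\widetilde{T}}
\newcommand{\zA}{\mathsf{A}}
\newcommand{\zB}{\mathsf{B}}
\newcommand{\zC}{\mathsf{C}}

\begin{document}

\title[Simple quotients of NEC groups]{Simple quotients of NEC groups via counting and bending of coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated non-elementary discrete group of isometries of the hyperbolic plane maps onto every finite simple group of sufficiently large rank, with a threshold independent of the field. It also maps onto $\tn{SL}_n(\ZZ)$ for all large $n$. This extends Higman's conjecture from alternating to classical groups and from Fuchsian groups to groups with reflections, and settles the existence problem underlying a conjecture of Liebeck and Shalev (2005). In particular, all finite simple groups of large rank are Hurwitz groups.
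\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Higman conjectured, and Everitt \cite{Eve00} proved, that a Fuchsian group maps onto all but finitely many alternating groups. The same cannot hold for all finite simple groups, since $\tn{PSL}_2(q)$ is a quotient of the $(2,3,7)$ triangle group only for special values of $q$ \cite{Mac69}. Liebeck and Shalev \cite{LS05} conjectured that such obstructions are confined to small rank: for a Fuchsian group $\Gamma$ and classical simple groups $G$ of rank at least some $f(\Gamma)$, a random homomorphism $\Gamma\to G$ should be onto with probability tending to $1$. For a general triangle group it has not been known, as far as we are aware, whether even one epimorphism exists.

The purpose of this article is to settle the existence problem. We do so for all discrete groups, including those with reflections.

\begin{theorem}\label{thm:main}
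Let $\Gamma\le\tn{Isom}(\HH)$ be finitely generated, discrete and non-elementary. There is $n_0=n_0(\Gamma)$ such that for all $n\geqslant n_0$ and all prime powers $q$, each of
\begin{equation*}
A_n,\quad\tn{SL}_n(q),\quad\tn{SU}_n(q),\quad\tn{Sp}_{2n}(q),\quad\Omega_{2n+1}(q),\quad\Omega^+_{2n}(q),\quad\Omega^-_{2n}(q)
\end{equation*}
is a quotient of $\Gamma$. If $\Gamma$ is cocompact, the epimorphism can be chosen so that no non-trivial torsion element is sent to the centre.
\end{theorem}

Declaring the rank of $A_n$ to be $n$, this says that $\Gamma$ maps onto every finite simple group of large enough rank. The construction makes no use of finiteness of the field. For a unital ring $R$, let $E_n(R)$ be the group generated by the elementary $n\times n$ matrices.

\begin{theorem}\label{thm:rings}
For $\Gamma$ as above and $s\geqslant1$ there is $n_0(\Gamma,s)$ such that $\Gamma$ maps onto $E_n(R)$ whenever $n\geqslant n_0(\Gamma,s)$ and $R$ is a ring generated by $s$ elements. In particular, $\Gamma$ maps onto $\tn{SL}_n(\ZZ)$ for all large $n$.
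\end{theorem}

Both theorems are proved in Section~\ref{ssec:main_pf}. Taking $\Gamma$ to be a triangle group in Theorem~\ref{thm:main} gives the following.

\begin{corollary}
Suppose $\frac1k+\frac1l+\frac1m<1$. Every finite simple group of sufficiently large rank is generated by three elements of orders exactly $k,l,m$ with product $1$. In particular, every finite simple group $G$ of sufficiently large rank is the automorphism group of a Riemann surface of genus $1+\frac{\#G}{84}$.
\end{corollary}

Regular maps of type $\{k,l\}$ correspond to torsion-free normal subgroups of the reflection group $[k,l]$. The map is non-orientable when the quotient group has no subgroup of index $2$, so we also obtain the next statement.

\begin{corollary}
Suppose $\frac1k+\frac1l<\frac12$. Every finite simple group of sufficiently large rank is the automorphism group of a non-orientable regular map of type $\{k,l\}$.
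\end{corollary}

\begin{remark}
We do not prove the probabilistic conjecture of \cite{LS05}, as our epimorphisms are of a very special form. We also make no attempt to estimate $n_0$.
\end{remark}

\subsection{Motivation and related work}

Our starting point is the work of Klukowski \cite{Klu26}, which extends that of Magee and Puder \cite{MP23} from surfaces to orbifolds. Its key idea is to count the coverings that contain a prescribed piece and to compare this with the count of all coverings. The frequency of the piece in degree $n$ is then governed by its Euler characteristic. We use this idea as an existence tool. An annulus has frequency of order $1$, so it occurs in connected coverings of \emph{every} large degree. Coverings of unrelated degrees therefore share a common subsurface, and along it their permutation representations can be mixed by matrices of our choice.

\subsubsection{Alternating quotients}

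Conder \cite{Con80,Con81} treated the $(2,3,k)$ triangle groups and their extensions by reflections, by joining explicit coset diagrams along ``handles'', a method due to Higman. Everitt \cite{Eve00} completed the Fuchsian case in this way, and Liebeck and Shalev \cite{LS04} gave a second proof by counting. To our knowledge the alternating case of Theorem~\ref{thm:main} is new for general groups with reflections.

\subsubsection{Hurwitz groups of large rank}

The closest earlier results concern the $(2,3,7)$ group. Lucchini, Tamburini and Wilson \cite{LTW00} showed that it maps onto $\tn{SL}_n(q)$ and $\tn{SL}_n(\ZZ)$ for $n\geqslant287$, and onto $E_n(R)$ for large $n$. Lucchini and Tamburini \cite{LT99} added several families of symplectic, unitary and orthogonal groups, not including $\Omega^-_{2n}(q)$, and Lucchini \cite{Luc99} passed to $(2,3,k)$. The idea of inserting matrices at the handles of a coset diagram is taken from these works. They rely on Conder's particular diagrams, and on the cycle structure of a particular word in them. Here counting replaces the diagrams, and Section~\ref{sec:isolate} replaces the cycle structure.

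\subsubsection{Character theory and deformations}

Liebeck and Shalev \cite{LS05} proved their conjecture for orientable signatures of genus at least $2$. Liebeck, Shalev and Tiep \cite{LST20} obtained results in smaller genus, assuming that the Euler characteristic is sufficiently negative and that $q\to\infty$ subject to congruence conditions. Larsen, Lubotzky and Marion \cite{LLM14} used deformation theory to find quotients of triangle groups of a given Lie type, for infinitely many $q$. None of these results covers all fields for an arbitrary signature.

\subsubsection{Other ingredients}

The formula in Section~\ref{sec:bending} is a variant of the bending of Thurston and Johnson--Millson \cite{JM87}. Keeping generators apart by placing them far from each other along a cyclic shift is an idea of B.~H. and H.~Neumann \cite{NN59}. Proposition~\ref{prop:separate} refines the cyclic case of Scott's separability theorem \cite{Sco78} by prescribing the index. Intransitive actions are discarded in its proof as in Dixon \cite{Dix69}.

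\subsection{Overview and organisation}

Section~\ref{sec:setup} defines pieces of coverings and lists the facts we need about the target groups. In Section~\ref{sec:master} we state Theorem~\ref{thm:master}, which provides a subsurface $T$ of large genus that occurs in coverings of all large degrees.

In Section~\ref{sec:bending} we take two coverings of coprime degrees containing $T$, and bend the sum of their permutation representations along curves in $T$. The result is onto as soon as its image contains one suitable element supported on a single block. Section~\ref{sec:isolate} is the technical core. It produces such an element from a word that does not depend on the target group, and completes the proofs of Theorems~\ref{thm:main} and \ref{thm:rings}.

Theorem~\ref{thm:master} is proved in Section~\ref{sec:counting}, by counting. Two auxiliary lemmas are left to Section~\ref{sec:aux}.

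\subsection{Notation}

The main symbols are as follows.

\smallskip
\noindent
\begin{tabular}{rl}
$N,Q,Y$&a normal surface subgroup of $\Gamma$, the group $\Gamma/N$, the surface $\HH/N$\\
$T,\wT,\Lambda$&a piece of $Y$, its lift to $\HH$, its fundamental group (Def~\ref{def:piece})\\
$G(X)$&the target group attached to a space $X$ (Def~\ref{def:space})\\
$\theta$&the homomorphism $N\to F_d$ dual to the curves $\alpha_i$ (Sec~\ref{sec:bending})\\
$U[\delta]$&the block of $V$ attached to the translate $\delta\wT$ (Sec~\ref{sec:bending})\\
$\pi,\phi$&the permutation representation and its bending (Sec~\ref{sec:bending})\\
$\zA,\zB,\zC$&the three zones (Sec~\ref{ssec:main_pf})
\end{tabular}

\section{Setup: NEC groups, pieces and target groups}\label{sec:setup}

By an \emph{NEC group} we mean a cocompact discrete subgroup of $\tn{Isom}(\HH)$, possibly with reflections. It suffices to prove the theorems for these. Indeed, any $\Gamma$ as in Theorem~\ref{thm:main} is the fundamental group of a compact orbifold of negative Euler characteristic. Apart from mirrors, its boundary consists of circles and of intervals with ends on mirrors. Cap the circles with cone points and the intervals with corner reflectors, all of large order. The Euler characteristic stays negative, so the new fundamental group is an NEC group, and it is a quotient of $\Gamma$.

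From now on $\Gamma$ is an NEC group, $\Gamma^+$ is its orientation-preserving subgroup, and $\Sigma=\HH/\Gamma$. A \emph{normal surface subgroup} is a torsion-free subgroup $N\le\Gamma^+$ that is normal and of finite index in $\Gamma$. The group $Q=\Gamma/N$ acts on the closed orientable surface $Y=\HH/N$.

\subsection{Pieces and splicing}\label{ssec:pieces}

\begin{definition}\label{def:piece}
A \emph{piece} is a compact connected subsurface $T\subseteq Y$, together with a component $\wT$ of its preimage in $\HH$. Let $\Lambda$ be the stabiliser of $\wT$ in $N$. A subgroup $J\le\Gamma$ \emph{contains} $T$ if
\begin{equation*}
\{\delta\in J\mid\delta\wT\cap\wT\neq\emptyset\}=\Lambda.
\end{equation*}
\end{definition}

Equivalently, $\Lambda\le J$ and $T=\wT/\Lambda$ embeds in the non-singular part of $\HH/J$. The group $N$ contains every piece.

Suppose that two coverings of $\Sigma$ contain the same annulus. To \emph{splice} them, cut both along the core curve and glue the left bank in each to the right bank in the other. The result is a compact orbifold with charts in $\HH$ and transition maps in $\Gamma$. Hence it is a covering of $\Sigma$, and its degree is the sum of the two degrees.

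\subsection{Target groups}

We treat three kinds of groups in parallel.

\begin{definition}\label{def:space}
A \emph{space} $X$ and its group $G(X)$ are of one of the following kinds.
\begin{itemize}
\item[(P)] $X$ is a free $\ZZ$-module with a finite basis, and $G(X)$ consists of the even permutation matrices.
\item[(L)] $X$ is a free right module with a finite basis over a fixed non-zero ring $R$ generated by $s$ elements, and $G(X)$ is generated by the elementary matrices.
\item[(F)] $X$ is a vector space over a fixed finite field, with an alternating, Hermitian or quadratic form whose associated sesquilinear form is non-degenerate. Then $G(X)$ is $\tn{Sp}(X)$, $\tn{SU}(X)$ or $\Omega(X)$ respectively.
\end{itemize}
A \emph{summand} is the span of a subset of the basis in kinds (P) and (L), and a non-degenerate subspace in kind (F). A \emph{cell} is a space with a basis $e,f$, which in kind (F) must be a hyperbolic pair.
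\end{definition}

Direct sums in kind (F) are orthogonal. An automorphism is \emph{supported} on a summand $X'$ if it preserves $X'$ and is the identity on the complementary summand. In this way $G(X')\le G(X)$. In kinds (P) and (F) we put $s=1$. Finite fields are generated by one element, so $\tn{SL}_n(q)$ is of kind (L) with $s=1$.

The following facts are routine, and are verified in Section~\ref{ssec:pf_groups}.

\begin{lemma}\label{lmm:groups}
Let $X$ be a space of dimension at least $8$.
\begin{enumerate}
\item\label{g:even} An even permutation of five or more isomorphic summands lies in $G(X)$.
\item\label{g:overlap} If two summands $X_1,X_2$ of dimension at least $8$ span $X$ and have a cell in common, then $G(X_1)$ and $G(X_2)$ generate $G(X)$.
\item\label{g:gen} If $X$ is a sum of four cells, then $G(X)$ is generated by $56(s+1)$ elements.
\item\label{g:normal} A $3$-cycle of cells normally generates $G(X)$.
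\item\label{g:link} Let $X=U_1\oplus U_2$, where $\dim U_2=b$ and $U_1$ is a sum of at least $b+4$ cells $\langle e_h,f_h\rangle$. Choose $b$ of these cells. There is $M\in G(X)$, supported on their sum with $U_2$, such that $G(U_1)$ and $M$ generate $G(X)$. In kinds (L) and (F) we can arrange that $M$ preserves the flag $0\subset E\subset E\oplus U_2\subset X$ and acts trivially on its successive quotients, where $E$ is the span of all the $e_h$.
\end{enumerate}
\end{lemma}

\section{Master embedding theorem}\label{sec:master}

All the topological input we need is contained in the next statement, whose proof is completed in Section~\ref{ssec:pf_master}.

\begin{theorem}\label{thm:master}
Let $\Gamma$ be an NEC group and $d\geqslant2$. There are a normal surface subgroup $N$, a piece $T\subset Y$, and disjoint simple closed curves $\alpha_1,\dots,\alpha_d$ in the interior of $T$ whose complement in $T$ is connected, such that the following hold.
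\begin{enumerate}
\item\label{m:even} $\#Q\geqslant16$, and $Q$ acts on itself by even permutations.
\item\label{m:generic} For $1\neq\xi\in Q$, the class $\xi[\alpha_1]\in H_1(Y;\QQ)$ is not in the span of $[\alpha_1],\dots,[\alpha_d]$.
\item\label{m:index} For every sufficiently large $n$, some subgroup of index $n$ in $\Gamma$ contains $T$.
\end{enumerate}
\end{theorem}

We use item~\ref{m:index} through the following consequence.

\begin{corollary}\label{cor:companion}
Some subgroup $J\le\Gamma$ contains $T$, has finite index $m\geqslant5$ coprime to $2\#Q$, and is such that $\Gamma$ acts on $\Gamma/J$ by even permutations.
\end{corollary}

\begin{proof}
For each large prime $p>2\#Q$ choose $J_p$ of index $p$ containing $T$. There are finitely many homomorphisms $\Gamma\to\{\pm1\}$, so for two primes $p\neq p'$ the actions on $\Gamma/J_p$ and $\Gamma/J_{p'}$ have the same sign character $\varepsilon$. The group $J=J_p\cap J_{p'}$ contains $T$. The indices are coprime, so $\Gamma/J\cong\Gamma/J_p\times\Gamma/J_{p'}$, and this action has sign $\varepsilon^{p+p'}=1$.
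\end{proof}

For Sections~\ref{sec:bending} and \ref{sec:isolate} we put $d=56(s+1)+3$ and fix $N,T,\alpha_i,J$ as above. They depend only on $\Gamma$ and $s$. After a small isotopy, the $\alpha_i$ are smooth, miss the points fixed by non-trivial orientation-preserving elements of $Q$, and are transverse to the curves fixed by the other elements. We co-orient each $\alpha_i$.

\section{Bending}\label{sec:bending}

Let $\widetilde\alpha_i$ be the preimage of $\alpha_i$ in $\wT$. The \emph{walls} are the translates $\delta\widetilde\alpha_i$, indexed by $i$ and $\delta\Lambda\in\Gamma/\Lambda$. They form a locally finite family. Fix a basepoint $o\in\wT$ on no wall. All paths below are transverse to the walls and have endpoints off them.

The walls with $\delta\in N$ are disjoint. Recording the crossings of a path with these walls, with signs, gives a word in the free group $F_d=\langle x_1,\dots,x_d\rangle$ that depends only on the endpoints. Paths from $o$ to $\nu o$ thus define a homomorphism
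\begin{equation*}
\theta\colon N\to F_d.
\end{equation*}
The exponent sum of $x_i$ in $\theta(\nu)$ is the intersection number of $\nu$ with $\alpha_i$. Since the $\alpha_i$ together do not separate $T$, we have $\theta(\Lambda)=F_d$.

Let $U_1,U_2$ be spaces of dimension at least $8$, and put $U=U_1\oplus U_2$. Define
\begin{equation*}
V=\bigoplus_{y\in\Gamma/N}U_1(y)\ \oplus\bigoplus_{y\in\Gamma/J}U_2(y),
\end{equation*}
where $U_i(y)$ is a copy of $U_i$. Permuting the summands gives a homomorphism $\pi\colon\Gamma\to G(V)$, by Lemma~\ref{lmm:groups}(\ref{g:even}). Let $K\le N$ be its kernel, which has finite index and does not depend on $U_1,U_2$. The \emph{block} of $\delta\in\Gamma$ is
\begin{equation*}
U[\delta]=U_1(\delta N)\oplus U_2(\delta J).
\end{equation*}
It is a copy of $U$ that depends only on $\delta\Lambda$. For $M\in G(U)$, write $M[\delta]\in G(V)$ for the corresponding element supported on $U[\delta]$. Because both $N$ and $J$ contain $T$, we have the basic property
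\begin{equation}\label{eq:disjoint}
\delta\wT\cap\delta'\wT\neq\emptyset\text{ and }\delta\Lambda\neq\delta'\Lambda\quad\Longrightarrow\quad\delta N\neq\delta'N\text{ and }\delta J\neq\delta'J.
\end{equation}
In words, distinct translates that meet have disjoint blocks.

Now choose any $M_1,\dots,M_d\in G(U)$, and let $\rho\colon F_d\to G(U)$ send $x_i$ to $M_i$. Along a path from $z$ to $z'$, write down $M_i[\delta]^{\pm1}$ at each crossing with $\delta\widetilde\alpha_i$, and multiply from left to right. Call the product $P(z,z')$. Simultaneous crossings give commuting factors by (\ref{eq:disjoint}).

The product does not depend on the path. To see this, take a small disc around any point. The translates of $\wT$ that meet the disc all contain its centre, so they have disjoint blocks, and each contributes at most one arc of a wall. A loop in the disc crosses every such arc algebraically zero times, so its product is trivial. The claim follows because $\HH$ is simply connected. By construction
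\begin{equation}\label{eq:cocycle}
P(z,z'')=P(z,z')P(z',z''),\qquad P(\delta z,\delta z')=\pi(\delta)P(z,z')\pi(\delta)^{-1}.
\end{equation}
Consequently the \emph{bending}
\begin{equation*}
\phi\colon\Gamma\to G(V),\qquad\phi(\delta)=P(o,\delta o)\,\pi(\delta)
\end{equation*}
is a homomorphism.

\begin{lemma}\label{lmm:bending}
The bending has the following properties.
\begin{enumerate}
\item\label{b:block} For $\lambda\in\Lambda$, the map $\phi(\lambda)$ preserves $U[1]$ and its complement, and acts on $U[1]$ by $\rho(\theta(\lambda))$.
\item\label{b:induced} Suppose that all $M_i$ lie in $G(U_1)$, and let $\nu\in K$. Then $\phi(\nu)$ is trivial on every $U_2(y)$. It acts on $U_1(N)$ by $\rho(\theta(\nu))$, and on $U_1(\delta N)$ by a conjugate of $\rho(\theta(\delta^{-1}\nu\delta))$.
\item\label{b:torsion} If $\delta\neq1$ has finite order, then $\phi(\delta)$ is conjugate to $\pi(\delta)$, and is not a scalar.
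\end{enumerate}
\end{lemma}

\begin{proof}
For (\ref{b:block}), join $o$ to $\lambda o$ inside $\wT$. By (\ref{eq:disjoint}), each factor is supported either on $U[1]$ or on its complement, and those of the first type spell $\theta(\lambda)$. The map $\pi(\lambda)$ is the identity on $U[1]$ and preserves its complement.

For (\ref{b:induced}), the summand $U_1(\delta N)$ is affected only by the walls indexed by elements of $\delta N$. After translation by $\delta^{-1}$, its factors spell the word of a path from $\delta^{-1}o$ to $(\delta^{-1}\nu\delta)\delta^{-1}o$. This word is conjugate to $\theta(\delta^{-1}\nu\delta)$.

For (\ref{b:torsion}), the general position of the $\alpha_i$ ensures that $\delta$ fixes a point $z$ on no wall. Then (\ref{eq:cocycle}) gives $\phi(\delta)=P(o,z)\pi(\delta)P(o,z)^{-1}$. As $\delta\notin N$, the map $\pi(\delta)$ moves the summand $U_1(N)$.
\end{proof}

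The next proposition reduces surjectivity to finding one element.

\begin{proposition}\label{prop:criterion}
Suppose that $\rho$ is onto, and that some element of $\phi(\Gamma)$ lies in $G(U[1])$ and normally generates it. Then $\phi$ is onto $G(V)$.
\end{proposition}

\begin{proof}
Put $H=\phi(\Gamma)$. By Lemma~\ref{lmm:bending}(\ref{b:block}), conjugation by $\phi(\Lambda)$ induces all inner automorphisms of $G(U[1])$. Hence $H\cap G(U[1])$ is normal in $G(U[1])$, and so $G(U[1])\le H$.

For $z$ on no wall, let $H_z=P(z,o)HP(z,o)^{-1}$. Since $P(\delta o,o)=\pi(\delta)\phi(\delta)^{-1}$, equation (\ref{eq:cocycle}) gives $H_{\delta z}=\pi(\delta)H_z\pi(\delta)^{-1}$. If $z\in\wT$, then $P(z,o)$ normalises $G(U[1])$ by (\ref{eq:disjoint}), so $G(U[1])\le H_z$. Therefore
\begin{equation*}
G(U[\delta])\le H_z\qquad\text{whenever}\qquad z\in\delta\wT.
\end{equation*}
When $z$ crosses a wall $\delta\widetilde\alpha_i$, the group $H_z$ is conjugated by $M_i[\delta]^{\pm1}$, which it already contains. So $H_z=H$ for all $z$, and $H$ contains $G(U[\delta])$ for every $\delta\in\Gamma$.

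The indices of $N$ and $J$ are coprime, so every sum $U_1(y)\oplus U_2(y')$ is a block. Apply Lemma~\ref{lmm:groups}(\ref{g:overlap}) repeatedly, first to the blocks with a fixed $y$, which share a cell of $U_1(y)$. Then apply it to the resulting spaces for varying $y$, which share a cell of some $U_2(y')$. This gives $H=G(V)$.
\end{proof}

\section{Isolating a block}\label{sec:isolate}

The difficulty in applying Proposition~\ref{prop:criterion} is that a path crosses walls belonging to many overlapping blocks, and that the word must be chosen before the field. We first find a word that is invisible to all summands $U_1(y)$ but one. We then make the part of $\rho$ that mixes $U_1$ with $U_2$ solvable, or finite in kind (P), so that this word does not see it either.

\subsection{Choice of a word}

Let $\bar\theta\colon N\to F_2=\langle x_1,x_2\rangle$ be $\theta$ followed by killing $x_3,\dots,x_d$. Write $K^{(3)}$ for the third derived subgroup of $K$.

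\begin{lemma}\label{lmm:word}
There is $w_0\in K^{(3)}$ such that $\bar\theta(w_0)\neq1$, and $\theta(\delta^{-1}w_0\delta)=1$ for all $\delta\in\Gamma\setminus N$.
\end{lemma}

\begin{proof}
For $\delta\notin N$ consider $K_\delta=\delta(\ker\theta)\delta^{-1}$. It is normal in $N$ and depends only on $\xi=\delta N$. Suppose that $\bar\theta(K_\delta)=1$. Then the intersection number with $\alpha_1$ vanishes on $K_\delta$, so it factors through $\nu\mapsto\theta(\delta^{-1}\nu\delta)$. It is therefore a linear combination of the intersection numbers with the curves $\xi\alpha_i$. This puts $\xi^{-1}[\alpha_1]$ in the span of the $[\alpha_i]$, contrary to Theorem~\ref{thm:master}(\ref{m:generic}). So $\bar\theta(K_\delta)\neq1$. Also $\bar\theta(K^{(3)})\neq1$, because $\bar\theta(K)$ has finite index in $F_2$.

If $L,L'$ are normal in $N$ and have non-trivial images in $F_2$, then $\bar\theta(L\cap L')\supseteq[\bar\theta(L),\bar\theta(L')]$. The latter group is non-trivial, since two non-trivial normal subgroups of $F_2$ never commute. Hence the intersection of $K^{(3)}$ with the finitely many $K_\delta$ has non-trivial image under $\bar\theta$.
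\end{proof}

\begin{lemma}\label{lmm:shift}
Let $t$ be the shift $h\mapsto h+1$ of $\ZZ$. For every $1\neq u\in F_2$ there is an even, finitely supported permutation $\sigma$ of $\ZZ$ with $u(t,\sigma)\neq1$.
\end{lemma}

\begin{proof}
Draw the reduced word $u$, read from right to left, as a segment whose oriented edges are labelled $x_1$ or $x_2$. Each maximal run of $x_1$-edges is consistently oriented. So the vertices can be injected into $\ZZ$ in such a way that every $x_1$-edge goes from some $h$ to $h+1$. As $u$ is reduced, the $x_2$-edges define a partial injection of $\ZZ$. Extend it to an even, finitely supported $\sigma$. Then $u(t,\sigma)$ sends one end of the segment to the other.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and \ref{thm:rings}}\label{ssec:main_pf}

\begin{proof}
We begin by fixing some constants, which depend only on $\Gamma$ and $s$. Take $w_0$ from Lemma~\ref{lmm:word}, and a path from $o$ to $w_0o$. Let $\kappa_0$ be its number of crossings with walls. Put
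\begin{equation*}
b_0=4\#Q+8,\qquad D=b_0m+2\#Q\cdot(b_0+2\kappa_0),\qquad w=w_0^{D!},\qquad\kappa=D!\,\kappa_0.
\end{equation*}
Then $w$ also satisfies the conclusions of Lemma~\ref{lmm:word}, and $o$ is joined to $wo$ by a path with $\kappa$ crossings. Choose $\sigma$ by Lemma~\ref{lmm:shift} for $u=\bar\theta(w)$.

Next we choose the spaces. Let the target be $G(X)$, where $X$ has large dimension $n$. We may disregard $\Omega_{2k+1}(q)$ for even $q$, since it is isomorphic to $\tn{Sp}_{2k}(q)$. As $m$ is coprime to $4\#Q$, there is $b$ with $8\leqslant b<b_0$ and $bm\equiv n-2\#Q\pmod{4\#Q}$. Thus
\begin{equation*}
n=2a\cdot\#Q+bm\qquad\text{with }a\text{ odd, and }b\equiv n\pmod2.
\end{equation*}
Let $U_1$ be a sum of $a$ cells indexed by $\ZZ/a$, and call the index of a cell its \emph{height}. Let $U_2$ be a space of dimension $b$ of the same kind as $X$. In the even-dimensional orthogonal case, give it the same type $\pm$ as $X$. Since $m$ is odd, $V$ then has this type too. In all cases $G(V)\cong G(X)$.

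Now we choose the matrices. Take three intervals $\zA,\zB,\zC\subset\ZZ/a$, called \emph{zones}, at distance more than $2\kappa+4$ from each other. Here $\zA$ contains the reduction modulo $a$ of the support of $\sigma$, while $\#\zB=b$ and $\#\zC=4$. This is possible once $n$ exceeds a bound depending only on $\Gamma$ and $s$. Define
\begin{itemize}
\item $M_1$ to be the cyclic shift of the cells of $U_1$, which is an even permutation;
\item $M_2$ to be the permutation $\sigma$ of the cells in $\zA$;
\item $M_3,\dots,M_{d-1}$ to be generators of the group of the four cells in $\zC$, from Lemma~\ref{lmm:groups}(\ref{g:gen});
\item $M_d$ to be the element from Lemma~\ref{lmm:groups}(\ref{g:link}), for the cells in $\zB$.
\end{itemize}
The shifts of the group of $\zC$ generate $G(U_1)$ by Lemma~\ref{lmm:groups}(\ref{g:overlap}). Together with $M_d$ they generate $G(U)$, so $\rho$ is onto. It remains to evaluate $\phi(w)$, which we do in three steps.

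In the first step we separate the zones. For a zone $\mathsf Z$, let $\phi^{\mathsf Z}$ be the bending in which the matrices belonging to the other two zones are replaced by $1$. Let $\phi^0$ be the bending in which only $M_1$ is kept. By Lemma~\ref{lmm:bending}(\ref{b:induced}) the group $\phi^0(K)$ is abelian, so $\phi^0$ is trivial on $[K,K]$.

Let $\nu\in[K,K]$, and suppose that $o$ is joined to $\nu o$ by a path with $k\leqslant\kappa$ crossings. Then $\phi(\nu)$ is a product of $k$ factors $M_i[\delta]^{\pm1}$. Move all factors with $i=1$ to the right, where they multiply to $\phi^0(\nu)=1$. Each remaining factor is thereby conjugated by at most $k$ shifts. It is now supported on the cells, in all the $U_1(y)$, of height within $k$ of its zone, together with the $U_2(y)$ if the zone is $\zB$. These three summands of $V$ are disjoint, so factors from different zones commute. The same computation shows that the factors from $\mathsf Z$ multiply to $\phi^{\mathsf Z}(\nu)$. Hence $\phi^{\mathsf Z}(\nu)$ has the support just described, and
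\begin{equation}\label{eq:zones}
\phi(\nu)=\phi^\zA(\nu)\,\phi^\zB(\nu)\,\phi^\zC(\nu).
\end{equation}

In the second step we show that $\phi^\zB(w)=1$. In kind (P), the first step shows that $\phi^\zB(w_0)$ is a permutation moving at most $D$ basis vectors, so its $D!$-th power is trivial. In kinds (L) and (F), let $\mathbf E$ be the sum of the copies of $E$ in all the $U_1(y)$, and let $\mathbf U$ be the sum of all the $U_2(y)$. The representation $\phi^\zB$ preserves the flag
\begin{equation*}
0\subset\mathbf E\subset\mathbf E\oplus\mathbf U\subset V,
\end{equation*}
and agrees with $\phi^0$ on its successive quotients. So $\phi^\zB([K,K])$ acts trivially on these three quotients, and is nilpotent of class at most $2$. It follows that $\phi^\zB$ kills $K^{(3)}$, which contains $w$.

In the third step we deal with the other two zones. Lemma~\ref{lmm:bending}(\ref{b:induced}) applies to $\phi^\zA$ and $\phi^\zC$. Since $\theta(\delta^{-1}w\delta)=1$ for $\delta\notin N$, both $\tau=\phi^\zA(w)$ and $\tau'=\phi^\zC(w)$ lie in $G(U_1(N))$. Moreover, $\tau$ is the permutation $u(t,\sigma)$ of the cells. This permutation of $\ZZ$ is non-trivial and supported within $\kappa$ of the support of $\sigma$, so it remains non-trivial modulo $a$. By (\ref{eq:zones}),
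\begin{equation*}
\phi(w)=\tau\tau'\in G(U[1]).
\end{equation*}
Take a $3$-cycle on one cell moved by $\tau$ and two cells further than $\kappa$ from both $\zA$ and $\zC$. It commutes with $\tau'$, and its commutator with $\tau$ is a $3$-cycle of cells. By Lemma~\ref{lmm:groups}(\ref{g:normal}), the element $\phi(w)$ normally generates $G(U[1])$.

Proposition~\ref{prop:criterion} now shows that $\phi$ is onto. The assertion about torsion follows from Lemma~\ref{lmm:bending}(\ref{b:torsion}), because the centres of the groups in Theorem~\ref{thm:main} consist of scalars.
\end{proof}

\section{Counting coverings}\label{sec:counting}

\subsection{Separating in a prescribed index}

We quote the main theorem of \cite{Klu26}. The Euler characteristic of a discrete group is that of its quotient orbifold, and is $-\infty$ if the group is not finitely generated.

\begin{theorem}[{\cite[Theorem 1.2]{Klu26}}]\label{thm:klu}
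Let $\Delta$ be an NEC group without reflections, and let $L\le\Delta$ be finitely generated. Let $\chi_{\max}$ be the largest Euler characteristic of a group between $L$ and $\Delta$, and let $c$ be the number of groups attaining it, which is finite. For a uniformly random homomorphism $\Delta\to S_n$, the expected number of points fixed by all of $L$ is $(c+o(1))\,n^{\chi_{\max}}$.
\end{theorem}

\begin{proposition}\label{prop:separate}
Let $\Delta$ be an orientation-preserving NEC group, let $\eta\in\Delta$ have infinite order, and let $\mathcal F\subset\Delta\setminus\langle\eta\rangle$ be finite. For every sufficiently large $n$, some subgroup of index $n$ in $\Delta$ contains $\eta$ and is disjoint from $\mathcal F$.
\end{proposition}

\begin{proof}
Let $C$ be the stabiliser in $\Delta$ of the axis of $\eta$, and let $\mathcal C$ be the finite set of groups between $\langle\eta\rangle$ and $C$. These have Euler characteristic $0$. Every other overgroup of $\langle\eta\rangle$ is non-elementary, so it has negative Euler characteristic.

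By Theorem~\ref{thm:klu}, for $L\in\mathcal C$ the expected number of fixed points of $L$ tends to $\#\{L'\in\mathcal C\mid L'\ge L\}$. By downward induction in $\mathcal C$, the expected number of points whose stabiliser meets $C$ exactly in $L$ tends to $1$. For $\delta\in\mathcal F\setminus C$, the expected number of fixed points of $\langle\eta,\delta\rangle$ tends to $0$. Call a point \emph{good} if its stabiliser contains $\eta$ and misses $\mathcal F$. We conclude that the expected number of good points is at least $1-o(1)$.

It remains to discard intransitive actions. Put $h_n=\#\tn{Hom}(\Delta,S_n)/n!$, with $h_0=1$. The expected number of fixed points of $\eta$ is bounded uniformly in the degree. Summing over the possible orbits of a good point, we see that intransitive actions contribute at most a constant times
\begin{equation}\label{eq:convolution}
\sum_{k=1}^{n-1}\frac{h_kh_{n-k}}{h_n}
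\end{equation}
to the expectation. The expected number of fixed points of the whole of $\Delta$ is $h_{n-1}/h_n$. So Theorem~\ref{thm:klu} gives $r_n=h_n/h_{n-1}\sim n^\mu$, where $\mu=-\chi(\Delta)>0$. For $k\leqslant n/2$ we have
\begin{equation*}
\frac{h_kh_{n-k}}{h_n}=\prod_{j=1}^k\frac{r_j}{r_{n-k+j}},\qquad\text{with}\qquad n-k+j\geqslant\max\left\{2j,\frac n2\right\}.
\end{equation*}
For large $n$ every factor is at most $2^{-\mu/2}$, and the first is $O(n^{-\mu})$. Hence (\ref{eq:convolution}) is $O(n^{-\mu})$. So some transitive action has a good point, and its stabiliser is the required subgroup.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:master}}\label{ssec:pf_master}

We need a covering with the properties below. The last one supplies a subgroup of odd index, and matters only when $\Gamma\neq\Gamma^+$. The proof is in Section~\ref{ssec:pf_cover}.

\begin{lemma}\label{lmm:cover}
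There is a normal surface subgroup $N$, with $Y$ of genus $g\geqslant d+2$, such that the following hold.
\begin{enumerate}
\item\label{c:even} $\#Q\geqslant16$, and $Q$ acts on itself by even permutations.
\item\label{c:eigen} For $1\neq\xi\in Q$, every eigenspace of $\xi$ in $H_1(Y;\QQ)$ has codimension greater than $4$.
\item\label{c:sylow} For some Sylow $2$-subgroup $S\le Q$, there is a non-separating simple closed curve $\beta'\subset Y$ disjoint from $\xi\beta'$ for all $1\neq\xi\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:master}]
Take $N$ and $\beta'$ from Lemma~\ref{lmm:cover}, so that item~\ref{m:even} holds. Choose a simple closed curve $\beta$ disjoint from $\beta'$ such that $Y\setminus(\beta\cup\beta')$ is connected. Let $T$ be a subsurface of genus $g-2$, with one boundary component, disjoint from $\beta\cup\beta'$.

We first choose the curves $\alpha_i$. The symplectic subspace $H_T=H_1(T;\QQ)$ has codimension $4$ in $H_1(Y;\QQ)$. By Lemma~\ref{lmm:cover}(\ref{c:eigen}) it contains a primitive integral vector $v$ that is not an eigenvector of any $\xi\neq1$. Put $L_1=\QQ v$. Suppose that $i<d$, and that $L_i\subset H_T$ is isotropic of dimension $i$ and contains no $\xi v$ with $\xi\neq1$. The orthogonal of $L_i$ in $H_T$ has dimension $2(g-2)-i>i+1$. So it contains a vector lying in none of the spaces $L_i+\QQ\xi v$, and adjoining this vector gives a suitable $L_{i+1}$.

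The lattice $L_d\cap H_1(T;\ZZ)$ has a basis starting with $v$, and this extends to a symplectic basis of $H_1(T;\ZZ)$. The mapping class group of $T$ surjects onto the symplectic group \cite[Chapter 6]{FM12}. So the basis of the lattice is realised by disjoint simple closed curves $\alpha_1,\dots,\alpha_d$ with connected complement. This proves item~\ref{m:generic}.

For item~\ref{m:index}, let $A$ and $A'$ be thin annuli around $\beta$ and $\beta'$, disjoint from each other and from $T$. Let $\eta\in N$ generate the stabiliser of the lift $\widetilde A$. The set of $\delta\in\Gamma^+$ with $\delta\widetilde A\cap\widetilde A\neq\emptyset$ is a finite union of double cosets of $\langle\eta\rangle$. Apply Proposition~\ref{prop:separate} to $\Gamma^+$, with $\mathcal F$ a set of representatives of the non-trivial ones. For every large $k$ we get a connected covering $Z_k$ of $\Sigma$, of degree $k[\Gamma:\Gamma^+]$, which contains $A$. By Lemma~\ref{lmm:cover}(\ref{c:sylow}), the covering $Y/S$ contains $A'$, and its degree $[Q:S]$ is odd.

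Splice $Y$ with $Z_k$ along $A$, and then, optionally, with $Y/S$ along $A'$. The result is connected, because $Y\setminus(\beta\cup\beta')$ is connected and every other component of the cut orbifolds is glued to it. It still contains $T$. Its degree is
\begin{equation*}
\#Q+k[\Gamma:\Gamma^+]\qquad\text{or}\qquad\#Q+k[\Gamma:\Gamma^+]+[Q:S].
\end{equation*}
Since $[\Gamma:\Gamma^+]\leqslant2$, every large integer occurs.
\end{proof}

\section{Proofs of auxiliary results}\label{sec:aux}

\subsection{Lemma~\ref{lmm:cover}}\label{ssec:pf_cover}

\begin{proof}
Start with any normal surface subgroup, which exists by Selberg's lemma. Let $N_0$ be the kernel of its map to mod $2$ homology. The surface $Y_0=\HH/N_0$ has genus $g_0\geqslant17$, and $Q_0=\Gamma/N_0$ contains $(\ZZ/2)^4$. For a large odd prime $\ell$, let $N$ be the kernel of the map from $N_0$ onto $W=H_1(Y_0;\ZZ/\ell)$. Then $W$ is a normal subgroup of $Q$ acting freely on $Y$, and $g=(g_0-1)\#W+1$.

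The Sylow $2$-subgroups of $Q$ are not cyclic. So an element of even order $k$ acts on $Q$ with an even number $\#Q/k$ of cycles of length $k$. This proves (\ref{c:even}).

Let $1\neq\xi\in Q_0$. If $\xi$ preserves orientation, its fixed space in $H_1(Y_0;\QQ)$ has dimension twice the genus of $Y_0/\langle\xi\rangle$. This is at most $g_0+1$ by the Riemann--Hurwitz formula. If $\xi$ reverses orientation, the fixed space is isotropic. In both cases $\xi-1$ has rank at least $3$, and this persists modulo $\ell$ when $\ell$ is large. In terms of centralisers,
\begin{equation}\label{eq:centraliser}
\#C_W(\xi)\leqslant\ell^{-3}\,\#W\qquad\text{for all }\xi\in Q\setminus W.
\end{equation}

We turn to (\ref{c:eigen}). The only possible rational eigenvalues are $\pm1$. If $\xi$ reverses orientation, both eigenspaces are isotropic, so they have codimension at least $g$. Suppose that $\xi\neq1$ preserves orientation. If $\xi\in W$, it has no fixed points. Otherwise it has at most $2g_0+2$ fixed points in $Y_0$, and above each of them at most $\#C_W(\xi)$ fixed points in $Y$. By (\ref{eq:centraliser}) it has fewer than $g$ fixed points when $\ell$ is large. The Lefschetz formula then bounds its trace on $H_1(Y;\QQ)$ by $g$ in absolute value. An eigenspace of codimension at most $4$ would make this absolute value at least $2g-8>g$.

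For (\ref{c:sylow}), fix a non-separating simple closed curve in $Y_0$. Let $\widetilde\beta$ be a lift of it to $\HH$, with stabiliser $\langle\eta\rangle$ in $N_0$. The image $\beta_1$ of $\widetilde\beta$ in $Y$ is a simple closed curve. It is non-separating, because some lift of a dual curve crosses it, always in the same direction. The elements $\delta\in\Gamma$ with $\delta\widetilde\beta\cap\widetilde\beta\neq\emptyset$ form $c$ double cosets of $\langle\eta\rangle$, where $c$ does not depend on $\ell$. As $\eta$ has order $\ell$ in $Q$, the set $B=\{\xi\in Q\mid\xi\beta_1\cap\beta_1\neq\emptyset\}$ has at most $c\ell^2$ elements.

A Sylow $2$-subgroup $S\le Q$ meets $W$ trivially, so $\#S\leqslant\#Q_0$. By (\ref{eq:centraliser}), the number of $\omega\in W$ such that $\omega^{-1}\xi\omega\in B$ for some $1\neq\xi\in S$ is at most
\begin{equation*}
\#Q_0\cdot c\ell^2\cdot\ell^{-3}\,\#W.
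\end{equation*}
This is less than $\#W$ for large $\ell$. For any other $\omega$, the curve $\beta'=\omega\beta_1$ is as required.
\end{proof}

\subsection{Lemma~\ref{lmm:groups}}\label{ssec:pf_groups}

In kind (F) we use standard properties of classical groups of dimension at least $8$, for which see \cite{Tay92}. The group $G(X)$ is quasisimple, and is the commutator subgroup of the isometry group. It is generated by the unipotent radicals of any two opposite proper parabolic subgroups. In kind (L) we write $e_{ij}(r)$ for elementary matrices, and recall that $[e_{ij}(r),e_{jk}(r')]=e_{ik}(rr')$ for distinct $i,j,k$.

\begin{proof}
(\ref{g:even}) In kind (F), use that alternating groups of degree at least $5$ are perfect. In the other kinds we have an even permutation of the basis, and its matrix is a product of elementary matrices.

(\ref{g:overlap}) This is standard in kind (P), and follows from the commutator relation in kind (L). In kind (F), let $\Pi=\langle e,f\rangle$ be the common cell. Let $\mathcal U_e(X)$ be the unipotent radical of the stabiliser of $\langle e\rangle$. Sending $x\in\mathcal U_e(X)$ to the component of $xf$ in $\Pi^\perp$ is a homomorphism onto $\Pi^\perp$. Its kernel is supported on $\Pi$, so it lies in $\mathcal U_e(X_1)$. The image of $\mathcal U_e(X_i)$ is $\Pi^\perp\cap X_i$, and these two subspaces span $\Pi^\perp$. Hence $\mathcal U_e(X_1)$ and $\mathcal U_e(X_2)$ generate $\mathcal U_e(X)$. The same holds with $f$ in place of $e$, and $\mathcal U_e(X),\mathcal U_f(X)$ generate $G(X)$.

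(\ref{g:gen}) In kinds (P) and (F) two elements suffice \cite{Ste62}. In kind (L) take all $e_{ij}(r)$, where $r$ is $1$ or one of the $s$ generators of $R$.

(\ref{g:normal}) In kinds (P) and (F) the group is quasisimple and the $3$-cycle is not central. In kind (L), suppose that the $3$-cycle sends the basis vector $i$ to $i'\neq i$ and fixes $j$. Its commutator with $e_{ij}(r)$ is $e_{i'j}(r)e_{ij}(-r)$. A further commutator with $e_{ki}(1)$, for $k\notin\{i,i',j\}$, gives $e_{kj}(\pm r)$. Conjugating by even permutations gives all elementary matrices.

(\ref{g:link}) Number the chosen cells $1,\dots,b$, and let $v_1,\dots,v_b$ be the basis of $U_2$, or any basis in kind (F).

In kind (P), let $M$ be the product of the $3$-cycles $(f_j\ v_j\ e_j)$. In kind (F), let $M$ be a product over $j$ of elements of $\mathcal U_{e_j}(\langle e_j,f_j\rangle\oplus U_2)$ that send $f_j$ to $f_j+v_j$ modulo $\langle e_j\rangle$. Each factor acts trivially on the quotients of the flag, and $Mf_j\equiv f_j+v_j$ modulo $E$. In both kinds, $U_1$ and $MU_1$ are summands that span $X$ and share a cell. So $G(U_1)$ and $MG(U_1)M^{-1}=G(MU_1)$ generate $G(X)$ by (\ref{g:overlap}).

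In kind (L), let $M$ send $f_j\mapsto f_j+v_j$ and $v_j\mapsto v_j+e_j$, and fix the other basis vectors. It is unitriangular with respect to the flag, so it lies in $G(X)$. Let $y$ be a basis vector in a cell that was not chosen, and write $^*$ for the dual basis. For $r\in R$ we have
\begin{align*}
M(1+f_jr\,y^*)M^{-1}&=(1+f_jr\,y^*)(1+v_jr\,y^*),\\
M^{-1}(1+yr\,e_j^*)M&=(1+yr\,e_j^*)(1+yr\,v_j^*).
\end{align*}
So $\langle G(U_1),M\rangle$ contains all elementary matrices between $y$ and the $v_j$, in both directions. By the commutator relation it is the whole of $G(X)$.
\end{proof}

\subsection*{Disclosure of computational assistance}

This article was written by a language model. No proof in it relies on a computer calculation.

\end{document}
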